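\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}\def\cO{{\mathcal O}}\def\cZ{{\mathcal Z}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}\def\fu{{\mathfrak u}}
\def\fk{{\mathfrak k}}\def\fn{{\mathfrak n}}\def\fz{{\mathfrak z}}
\def\fa{{\mathfrak a}}\def\fs{{\mathfrak s}}\def\fr{{\mathfrak r}}
\def\fl{{\mathfrak l}}\def\fm{{\mathfrak m}}\def\fp{{\mathfrak p}}
\def\sltwo{{\mathfrak{sl}_2}}\def\so{{\mathfrak{so}}}\def\aff{{\mathfrak{aff}}}
\def\ad{\operatorname{ad}}\def\tr{\operatorname{tr}}\def\vol{\mathrm{vol}}

\begin{document}

\title[Holomorphic metrics in dimension four]{Uniformization of holomorphic Riemannian metrics on compact complex 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
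We solve the uniformization problem for compact complex 4-manifolds carrying a holomorphic Riemannian metric. Some finite unramified cover carries a locally homogeneous metric which is either a plane wave or locally the product of a line and the holomorphic 3-sphere. In contrast with lower dimensions, locally symmetric models do not suffice.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{holomorphic Riemannian metric} on a complex manifold $M$ is a holomorphic symmetric form $g$ which identifies $TM$ with its dual. It has a holomorphic Levi-Civita connection $\nabla$, with curvature $R$.

In low dimension, the compact manifolds carrying such a metric are uniformized by spaces of constant curvature. Among surfaces \cite{Du1}, and among K\"ahler manifolds \cite{IKO}, they are finitely covered by tori. In dimension three, Dumitrescu and Zeghib \cite{DZ} proved that a finite cover carries a metric which is flat or modelled on the holomorphic sphere $S_3$, that is, on $SL(2,\CC)$ with its Killing form.

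We treat dimension four, where a new family of models is needed. A metric is a \emph{plane wave} if it locally has a parallel null vector field $z\neq0$ such that $R$ is a section of $S^2(z\wedge z^\perp)$ and $\nabla_XR=0$ for $X\perp z$. In suitable coordinates (see \cite{GL}) it reads
$$2\,du\,dv+dx_1^2+dx_2^2+\textstyle\sum A_{ij}(u)x_ix_j\,du^2 .$$
Flat metrics are included.

\begin{theorem}\label{main}
Let $M$ be a compact connected complex $4$-manifold with a holomorphic Riemannian metric. Then a finite unramified cover of $M$ carries a locally homogeneous holomorphic Riemannian metric which is either a plane wave or locally isometric to $\CC\times S_3$.
\end{theorem}

Non-symmetric plane waves cannot be removed from this list.

\begin{theorem}\label{exotic}
There is a compact complex $4$-manifold which has a holomorphic Riemannian metric, and none of whose finite unramified covers has a locally symmetric one.
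\end{theorem}

Theorem \ref{main} follows from a more precise statement.

\begin{theorem}\label{precise}
Let $M$ be as in Theorem \ref{main}, and let $\fg$ be the Lie algebra of local holomorphic vector fields preserving all global holomorphic tensors of $M$.

(i) The algebra $\fg$ is transitive at every point.

(ii) On a finite unramified cover, $\fg$ preserves a metric which is a plane wave or locally isometric to $\CC\times S_3$.
\end{theorem}

These are statements about local models. We neither list the manifolds modelled on each of them nor prove that they are all complete.

\subsection*{Related works}
The starting point of \cite{DZ} is Dumitrescu's local homogeneity theorem in dimension three \cite{Du2}. Local homogeneity in higher dimension was conjectured by Biswas and Dumitrescu \cite{BD1}, who regard it as a step towards classification \cite{BD2}. We know of no published proof in dimension four, so we give one here. For results under assumptions on the algebraic dimension, see \cite{BD1,BCDG}. Tables of homogeneous $4$-dimensional metrics, such as \cite{FR}, are not used.

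We rely on two obstructions that go back to the real theory of geometric structures. The first is that an invariant volume form survives in Lie algebra cohomology (Goldman--Hirsch \cite{GH}, Morita \cite{Mor}). The second compares this form with characteristic classes, in the manner of Benoist--Labourie \cite{BL}.

\subsection*{Plan of the proof}
The strategy is that of \cite{DZ}. We sort Killing algebras by their isotropy, use the degenerate foliation attached to a unipotent isotropy, and look for a better metric among the invariant ones. The models that resist are eliminated by proving completeness and studying the Malcev hull of the holonomy.

Section \ref{examples} describes the models and proves Theorem \ref{exotic}. Sections \ref{killing} and \ref{homogeneity} prove Theorem \ref{precise}(i). Sections \ref{reductive} and \ref{unipotent} prove (ii).

\section{Examples}\label{examples}

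In this section $\fg$ is a transitive Lie algebra of Killing fields in dimension four, with isotropy $\fh$, and $T=\fg/\fh$. We write $\aff$, $\mathfrak{heis}$ and $\mathfrak{sol}$ for the Lie algebras of the affine group of $\CC$, of the Heisenberg group and of the isometry group of flat $\CC^2$.

\subsection*{Plane waves}

\begin{lemma}\label{wave}
Let $\fz\subset\fn$ be ideals of $\fg$ with $\dim\fz=1$, $[\fn,\fz]=0$ and $[\fn,\fn]\subset\fz$. Assume that the image of $\fz$ in $T$ is a null line, whose orthogonal is the image of $\fn$. Then $g$ is a plane wave.
\end{lemma}

\begin{proof}
The hypotheses hold at every point, since $\fz$ and $\fn$ are ideals. Let $z$ span $\fz$. Locally $z^\flat=f\,du$, where the level sets of $u$ are the $\fn$-orbits. As $\fn$ preserves $z^\flat$, the function $f$ depends only on $u$. So $z^\flat$ is closed, and the Killing field $z$ is parallel.

For $X,X',X''\in\fn$, Koszul's formula gives $g(\nabla_{X'}X,X'')=0$, and $\nabla_zX=0$. Hence $\nabla X$ is a section of the parallel bundle $z\wedge z^\perp$, and so is $R(v,X)=\nabla_v\nabla X$ for every $v$. The bivectors $v\wedge X$ span $\Lambda^2TM$, so $R\in S^2(z\wedge z^\perp)$. Finally $z\wedge z^\perp$ is an abelian Lie algebra, so $\nabla_XR=L_XR=0$.
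\end{proof}

\subsection*{Products}

\begin{lemma}\label{product}
Let $\fg=\sltwo\oplus\fr$, let $\psi:\fr\to\sltwo$ be a homomorphism, and let $\fh$ be the graph of $\psi$ over an ideal $\fr'\subset\fr$ of codimension one. Then $\fg$ preserves a metric locally isometric to $\CC\times S_3$.
\end{lemma}

\begin{proof}
Let $\sltwo$ act on $S_3$ on the left. Let $\fr$ act on $S_3$ on the right through $\psi$, and on $\CC=\fr/\fr'$ by translations. This action is isometric and transitive, with isotropy $\fh$.
\end{proof}

\subsection*{Lie groups}
A $4$-dimensional unimodular Lie algebra is $\sltwo\oplus\CC$ or solvable. In the solvable case it has a nilpotent ideal $\fn$ of dimension three, because the only algebra with a smaller nilradical is $\aff\oplus\aff$. Take for $\fz$ the center of $\fn$ if $\fn=\mathfrak{heis}$, and any $1$-dimensional ideal inside $\fn$ otherwise. Any metric with $\fz^\perp=\fn$ is a plane wave. Thus:

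\begin{proposition}\label{groups}
Every $4$-dimensional unimodular complex Lie group has a left invariant metric which is a plane wave or locally isometric to $\CC\times S_3$.
\end{proposition}

\subsection*{A manifold with no symmetric metric}

\begin{proof}[Proof of Theorem \ref{exotic}]
Let $A\in SL(3,\ZZ)$ have characteristic polynomial $X^3-X-1$, with roots $\mu,\bar\mu$ and $\lambda>1$. Let $w_1,w_2,w_3$ be corresponding eigencoordinates on $\CC^3$. Let $M$ be the quotient of $\CC\times(\CC^3/\ZZ[i]^3)$ by
$$(t,w)\mapsto(t+2\pi i,w),\qquad(t,w)\mapsto(t+\log\lambda,Aw).$$
The tensors $dt$, $e^{-t}dw_3$ and $e^tdw_1dw_2$ descend to $M$. So $T^*M=\cO^2\oplus\ell\oplus\ell^{-1}$, where $\ell$ is spanned by $dw_1$.

By Fourier expansion in $t$, a non-zero section of $\ell^j$ would give $\lambda^m\mu^j=1$ for some $m\in\ZZ$. This forces $j=0$, since no other power of $\mu$ is real. Taking norms, $\ell^j$ has no non-zero section on any finite cover when $j\ne0$. Hence the metrics on such a cover are exactly the tensors
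$$q(dt,e^{-t}dw_3)+c\,e^tdw_1dw_2,$$
with $q$ a non-degenerate quadratic form and $c\neq0$.

Rescaling the $w_i$ and adding a multiple of $e^t$ to $w_3$ brings such a metric locally to one of the forms
$$a\,dt^2+e^{-2t}dw_3^2+e^tdw_1dw_2,\qquad 2e^{-t}dt\,dw_3+e^tdw_1dw_2 .$$
The second is a plane wave, with $u=e^{-t}$. Both have Ricci tensor $-\frac32dt^2$, and in neither is $dt$ parallel. So neither is locally symmetric.
\end{proof}

\section{Geometry of the Killing algebra}\label{killing}

Here $(M,g)$ is compact and connected, of any dimension $n$. After a double cover, $g$ has a holomorphic volume form $\vol$. A non-zero holomorphic form of top degree on a compact complex manifold is never exact, as one sees by pairing it with its conjugate. In particular, global holomorphic vector fields have zero divergence.

\subsection{Generic orbits}
A \emph{tensor} is a global holomorphic section of a sum of tensor powers of $TM$. From now on, a \emph{Killing field} is a local holomorphic vector field preserving all tensors, and \emph{invariant} means preserved by Killing fields.

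Let $P$ be the bundle of oriented orthonormal frames, with group $S=SO(n,\CC)$ and its canonical parallelism. The components of tensors form an algebra $\mathcal A$ of functions on $P$. It contains the structure functions of the parallelism and is stable under its vector fields. By the theorem of Nomizu and its extensions \cite{No,DG}, the Killing fields form a local system $\fg$ of finite dimensional Lie algebras. Lifting to $P$ identifies $\fg$ with $\bigcap_{f\in\mathcal A}\ker d_pf$ at every $p\in P$. A finite cover does not change $\fg$, because the components of its tensors are integral over $\mathcal A$.

By noetherianity, finitely many tensors define an equivariant map $\Phi$ from $P$ to a representation of $S$, with $\ker d\Phi=\bigcap_f\ker df$. Let $\cZ$ be the Zariski closure of its image. By Rosenlicht's theorem \cite{PV}, a smooth dense open set $\cZ^\circ$ has a smooth geometric quotient $Y^\circ$, with function field $\CC(\cZ)^S$. We obtain a map $\pi:U\to Y^\circ$ on a dense Zariski open set $U\subset M$.

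\begin{lemma}\label{ratio}
Let $f$ be a rational function on $Y^\circ$, viewed on $U$.

(i) There are tensors $s_1$ and $s_2\ne0$ with $s_1=fs_2$.

(ii) Every global holomorphic vector field $X$ satisfies $Xf=0$.
\end{lemma}

\begin{proof}
(i) The denominators of $f$ form a non-zero $S$-stable ideal of $\CC[\cZ]$. A non-zero finite dimensional submodule of it defines $s_2$, and its product with $f$ defines $s_1$.

(ii) The flow $\varphi^t$ of $X$ acts linearly on the finite dimensional space of tensors containing $s_1$ and $s_2$. So, for generic $x$, the function $f(\varphi^tx)$ is a quotient of exponential polynomials in $t$, with exponents in a fixed finite set. Multiply $X$ by a constant so that these exponents have distinct real parts. Then $f(\varphi^tx)$ has a limit in $\mathbb P^1$ as the real number $t$ tends to $+\infty$. If $x$ is recurrent, this limit equals $f(\varphi^sx)$ for all small real $s$. Recurrent points are dense, since the flow preserves $\vol$.
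\end{proof}

By (i), $\pi$ is meromorphic on $M$. Its image is Zariski dense, so it is dominant (compare \cite{Du3}). After shrinking $Y^\circ$, the maps $\pi$ and $\Phi$ are submersions onto $Y^\circ$ and $\cZ^\circ$, and the components of the fibers of $\pi$ are the $\fg$-orbits in $U$. Let $k$ be their dimension and $d=n-k$.

For $x\in U$, the isotropy $\fh_x\subset\so(T_xM)$ is the Lie algebra of the stabilizer of a point of $\cZ^\circ$. Let $\fu_x$ be its unipotent radical and $r=\dim\fh_x/\fu_x$. We may assume $r$ constant.

If $d>0$, then $s_1-cs_2$ is a non-zero tensor with a zero, for $f$ non-constant and $c$ generic. Given a filtration of $TM$ by invariant subbundles, its first non-zero graded component is an invariant section with a zero. We call this section a \emph{leading component}.

\subsection{The orbit foliation}

\begin{proposition}\label{orbits}
(i) For $x\in U$, a generator $\nu$ of $\det(\fg/\fu_x)^*\subset\Lambda^{k+r}\fg^*$ is a cocycle, and its class in $H^{k+r}(\fg)$ is not zero.

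(ii) The $\fg$-orbits in $M$ are the leaves of a holomorphic foliation, with compact leaves of finite holonomy. The leaf space $Y$ is a compact Moishezon orbifold of dimension $d$.
\end{proposition}

\begin{proof}
We may assume $k>0$. Choose a modification of $M$, isomorphic over $U$, on which $\pi$ is holomorphic and the complement of $U$ is a simple normal crossing divisor. After shrinking $Y^\circ$, this pair is smooth and topologically locally trivial over $Y^\circ$. An orbit $F\subset U$ is then the complement of a divisor in a compact manifold $\widetilde F$.

The invariant volume forms $w$ on $F$ are the quotients of $\vol$ by volume elements of $Y^\circ$. They extend to $\widetilde F$, so $m(w)=i^{k^2}\int_Fw\wedge\bar w$ is finite and positive. The form $\tr(AB)$ on $\fh_x$ has kernel $\fu_x$, and defines up to sign a volume form $\beta$ on $\fh_x/\fu_x$. Together, $w$ and $\beta$ give a generator $\nu_x(w)$ of $\det(\fg/\fu_x)^*$.

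\emph{Step 1. Locally on $U$ there is a constant Hermitian form $Q$ on $H^{k+r}(\fg)$ such that}
\begin{equation}\label{mass}
m(w)=Q([\nu_x(w)],[\nu_x(w)]).
\end{equation}

By Richardson's theorem \cite{Ri}, the Levi subgroups of generic stabilizers are all conjugate to one group $S_0$. After shrinking $Y^\circ$, each of its points lies in a ball $\Delta$ with a holomorphic section $\zeta:\Delta\to\cZ^\circ$ fixed by $S_0$. Let $K$ be a maximal compact subgroup of $S_0$ and $P_1=\Phi^{-1}(\zeta(\Delta))$. The fibration $P_1/K\to\pi^{-1}(\Delta)$ has contractible fibers. So $P_1$ contains a smooth principal $K$-bundle $B$ over $\pi^{-1}(\Delta)$.

Pass to connected components, replacing $K$ by an open subgroup. The fibers $P_y$ of $P_1\to\Delta$ are then $\fg$-orbits in $P$, lying over orbits $F_y\subset U$. Near a section of $P_1\to\Delta$, the Killing flows identify $P_1$ with an open set of $G\times\Delta$, where $G$ integrates $\fg$. The Maurer--Cartan form of $G$ gives an invariant flat $\fg$-valued $1$-form $\theta$. Its coefficients in the parallelism depend only on $y$. Hence $\theta$ extends to the whole of $P_1$.

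Let $w_y$ be the quotient of $\vol$ by the coordinate volume of $\Delta$, and let $\nu_y$ be $\nu_x(w_y)$ at the point of the section. On $P_y$ we have $\nu_y(\theta)=w_y\wedge\beta$, because both sides are invariant. This form comes from a holomorphic form of top degree on the quotient of $P_y$ by the unipotent radical of the stabilizer. So $\nu_y$ is a cocycle.

Identify the pairs $(\widetilde F_y,F_y)$ topologically with one pair $(\widetilde F,F)$. Evaluation on $\theta$, followed by integration along the fibers of $B$, is a linear map $H^{k+r}(\fg)\to H^k(F)$. It sends $[\nu_y]$ to $c[w_y]$, where $c\neq0$ does not depend on $y$.

Suppose $\sum a_j[\nu_{y_j}]=0$. Then the class $\sum a_j[w_{y_j}]\in H^k(\widetilde F)$ vanishes on $F$. Each $\bar w_y$ restricts to zero on the boundary divisor, so its class comes from $H^k_c(F)$, and the product of the two classes is zero. Therefore
$$Q([\nu_y],[\nu_{y'}])=i^{k^2}\int_{\widetilde F}[w_y]\cup[\bar w_{y'}]$$
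defines a Hermitian form on the span of the $[\nu_y]$. Extend it arbitrarily. Since $\fg$ acts trivially on its cohomology, $[\nu_x(w)]$ is locally constant along an orbit. This proves \eqref{mass}, and hence (i).

\emph{Step 2. A uniform bound.} Fix Hermitian metrics on $M$ and on the bundle $\fg$. Let $J(x)$ be the norm of the $k$-th exterior power of the evaluation $\fg\to T_xM$.

By Step 1, $m$ is real analytic. Over a ball of $M$ the local system is trivial, and the intersection of the ball with $U$ is connected. So \eqref{mass} holds on this intersection with a single form $Q$. By compactness, $m(w)\le C|\nu_x(w)|^2$ on $U$.

Now $|\nu_x(w)|=|w(x)|\,J(x)\,|\beta|$. The factor $|\beta|$ is bounded, because $\tr(\nabla X\nabla X')$ is a continuous form on the bundle $\fg$ over $M$. Thus $m(w)J^{-2}\le C'|w|^2$. Integrating for the Hermitian volume gives
\begin{equation}\label{bound}
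\int_FJ^{-2}\le C''\qquad\text{for every orbit }F\subset U.
\end{equation}

\emph{Step 3. All orbits have dimension $k$.} Suppose that the orbit of $x_0$ has dimension $k-j$, with $j>0$. The flows of $k-j$ Killing fields, applied to a transversal, give coordinates $(t,v)$ at $x_0$ in which this orbit is $v=0$. There $J\le C|v|^j$, and the closure of an orbit $F\subset U$ is the product of a polydisc with an analytic set $\Sigma$ of pure dimension $j$.

We can choose $F$ so that $\Sigma$ contains a point $v_0$ with $\varepsilon=|v_0|$ arbitrarily small. By Lelong's inequality, $\Sigma\cap B(v_0,s)$ has volume at least $cs^{2j}$. Hence $\int_\Sigma|v|^{-2j}\ge c'\log(1/\varepsilon)$ for small $\varepsilon$. This contradicts \eqref{bound}.

So the orbits form a foliation. The closure of an orbit $F\subset U$ is an invariant irreducible analytic set of dimension $k$, hence a compact leaf. By \eqref{bound}, these leaves have bounded volume. Their union is dense and the volume of leaves is lower semicontinuous, so all leaves are compact with bounded volume. By Epstein's theorem \cite{Ep}, they have finite holonomy, and $Y$ is an orbifold. The rational functions of $Y^\circ$ show that it is Moishezon.
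\end{proof}

\section{Local homogeneity}\label{homogeneity}

Let $n=4$. We assume $d>0$ and reach a contradiction, passing freely to finite covers.

Write $\pi:M\to Y$ for the projection and $V$ for the tangent bundle of the leaves. Then $V^\perp=\pi^*\Omega^1_Y$ and $\det V=\pi^*K_Y$. The isotropy algebras form a subbundle $\fh$ of $\fg\otimes\cO$, with quotient $V$, so
\begin{equation}\label{det}
\det\fg=\pi^*K_Y\otimes\det\fh .
\end{equation}
If a Killing field $X$ vanishes at $x$, the skew endomorphism $\nabla X(x)$ has its image in $V_x$. This embeds $\fh$ in $\Lambda^2V$. Put $\chi=\tr\ad\in\fg^*$.

\begin{lemma}\label{character}
If $\fh=0$, then $\chi=0$. If $\fh$ has rank one, then $\chi$ induces an invariant section $\beta$ of $V^*$ which vanishes on $\fh\cdot TM$. It has no zeros if $\chi\ne0$.
\end{lemma}

\begin{proof}
In the first case the top cohomology of $\fg$ is non-zero, by Proposition \ref{orbits}. In the second case $\fh$ acts with trace zero on $V$ and on itself, so $\chi$ factors through $V$. Differentiating the constant $\beta(X)=\chi(X)$ at a zero of $X$ gives $\beta(\nabla X)=0$ there.
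\end{proof}

\begin{lemma}\label{residue}
If a line bundle on $Y$ has a holomorphic connection, its non-zero sections have no zeros.
\end{lemma}

\begin{proof}
Through a zero of a section $s$ passes a compact curve lying neither in the zero set nor in the singular set, since $Y$ is Moishezon. On its normalization, $\nabla s/s$ has poles, all with positive residue. This is impossible.
\end{proof}

\subsection{The case $d=1$}
If $\deg K_Y<0$, a finite cover makes $Y$ a simply connected orbifold sphere. The periods of $\vol$ along $3$-cycles of the fibers are then holomorphic $1$-forms on $Y$, not all zero, which is absurd. So we may assume that $\pi$ is a submersion onto a curve of positive genus.

Put $K=\pi^*K_Y=V^\perp$. Let $u$ be a local coordinate on $Y$ and $\xi=\nabla u$. The restriction of $g$ to $K$ is a section of $K_Y^{-2}$. If it is not zero, then $Y$ is elliptic and $\xi$ is a global field transverse to the fibers, against Lemma \ref{ratio}. Hence $K\subset V$. The bundle $W=V/K$ is the sum $\ell\oplus\ell^{-1}$ of its null lines. We write $d_F$ for the differential along the fibers.

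\subsubsection*{Genus one}
Now $\xi$ is global. A leading component shows that $\ell^a=\pi^*\cO(D)$ with $a\neq0$ and $\deg D>0$. After exchanging the null lines and passing to a finite cover, $\ell=\pi^*\ell_0$ with $\deg\ell_0>0$.

The map $\alpha\mapsto i_\xi d_F\alpha$ is an endomorphism of $\pi_*W^*=\ell_0\oplus\ell_0^{-1}$. It is traceless, because $\xi$ preserves the volume of the fibers. It preserves $\ell_0$ by degrees, with a constant eigenvalue $c$.

If $c=0$, then $d_F$ maps $\ell_0$ to $\pi_*\Lambda^2W^*=\cO_Y$, hence to zero. Periods then embed $\ell_0$ in the flat bundle $R^1\pi_*\CC\otimes\cO_Y$. But a flat bundle on an elliptic curve is filtered by line bundles of degree zero.

If $c\ne0$, the image of $d_F$ is a complement of $\Lambda^2W^*$ in $\Lambda^2V^*\simeq V$, that is, a complement $W'$ of $K$ in $V$. The plane $W'^\perp$ contains a unique null vector $X$ with $g(X,\xi)=1$. This global field contradicts Lemma \ref{ratio}.

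\subsubsection*{Genus at least two}
Let $\kappa=\deg K_Y>0$. Say that a line bundle acted on by $\fg$ has \emph{degree} $\delta$ if, for some $a>0$, its $a$-th power is the pull-back of a bundle of degree $a\delta$, the pulled back sections being invariant. A line bundle with a non-zero invariant section has degree $\ge0$. If a flat line bundle has a degree and its flat sections are invariant, the connection descends to $Y$ and the degree is zero.

By \eqref{det} and Lemma \ref{character}, it follows that $\fh\ne0$.

The Hessian $\nabla du$ is an invariant section of $S^2V$, since $\xi$ is null. It is traceless, since $\xi$ has zero divergence along the fibers. Modulo $K^2$ it is tensorial in $du$, and it is not zero modulo $K^2$, for otherwise $K_Y$ would have a holomorphic connection. So we get a non-zero invariant section, either $\sigma$ of $(\ell^2\oplus\ell^{-2})\otimes K^{-1}$ or, when $\sigma$ vanishes, $\tau$ of $W$.

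The isotropy fixes this section, so it acts trivially on $W$. Thus $\fh=K\wedge I$ for a non-zero subbundle $I\subset W$. Invariance of the Hessian gives $I\subset\ker\sigma$ in the first case and $I\subset\tau^\perp$ in the second. So $I$ is a line bundle.

We claim that $I$ has degree $\geq0$. One of the two components of $\sigma$ vanishes, since their product is a section of $K^{-2}$. If $\sigma$ lies in $\ell^2\otimes K^{-1}$, then $I=\ell$ has positive degree. If $\tau$ is null, it is a section of $I$. Otherwise its two components have no zeros, and $I$ is trivial. This proves the claim.

So $\det\fg=K^2\otimes I$ has positive degree, and $\chi\ne0$. By Lemma \ref{character}, $\beta$ is a nowhere vanishing section of $W^*$ with kernel $I$. The product of its two components is constant, so one of them has no zeros. Hence $W$ and $I$ are trivialized by invariant sections. Complete $\beta$ to an invariant frame $(\alpha,\beta)$ of $W^*$.

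Contraction with $d_F\alpha$ maps $K$ to $W^*$, so it is zero, and $d_F\alpha=c\,\beta\wedge\alpha$ with $c$ constant. Let $\fa=\ker\chi$, and let $\fz\subset\fa$ be the ideal of Killing fields everywhere tangent to $K$. For $X\in\fg$ and $X'\in\fa$, invariance of $\alpha$ gives
$$\alpha([X,X'])=d_F\alpha(X,X')=c\chi(X)\alpha(X').$$
So $\fg$ acts on $\fa/\fz$ by the scalar $c\chi$.

If $\fz=0$, each $\fh_x\subset\fa$ is an ideal, whereas it acts non-trivially on $V_x$. A non-zero element of $\fz$ has no zeros, since a skew endomorphism cannot have rank one. Therefore $\fz\otimes\cO=K$, and $\det(\fa/\fz)=\fh\otimes I$ has degree $\kappa$. Comparing traces, $\fg$ acts on $\fz$ by $(1-2c)\chi$.

An element $X$ with $\chi(X)=1$ has eigenvalues $0,c,c,1-2c$ on $\fg$, hence $1$, $2c$ and $1-c$ on $\Lambda^3\fg$. It acts trivially on $H^3(\fg)$, which is non-zero by Proposition \ref{orbits}. So $c=0$ or $c=1$. Accordingly, $\fg$ acts trivially on the flat line bundle $\det(\fa/\fz)$ or $\fz^2\otimes\det(\fa/\fz)$. Their degrees are $\kappa$ and $3\kappa$, a contradiction.

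\subsection{The case $d=2$}
Here $\fh=0$ or $\fh=\Lambda^2V$. In both cases $\chi=0$, by Lemma \ref{character}. By \eqref{det}, $K_Y$ or $K_Y^2$ is flat, so $K_Y$ is flat. Let $b\in H^0(Y,S^2TY)$ be the restriction of $g$ to $V^\perp$.

Suppose that $\det b\neq0$. It has no zeros by Lemma \ref{residue}, so $TM=V\oplus V^\perp$. On a double cover both summands split into null lines, and each line inherits a holomorphic connection. A leading component is then a section with zeros of a bundle $\pi^*\cO(D)$ with a holomorphic connection. Differentiating along $V^\perp$ makes this connection descend to $Y$, against Lemma \ref{residue}.

So $\det b=0$. On a finite cover the monodromy group of $K_Y$ is torsion free, and the local groups of $Y$ lie in $SL(2,\CC)$. Then $Y$ is a Moishezon surface with rational double points, hence projective \cite{Ar}. It is not uniruled, as $K_Y\equiv0$.

By Miyaoka's theorem \cite{Mi}, $\Omega^1_Y$ is nef on a general sufficiently ample curve $C$, which avoids the singular points. Having degree zero, it is semistable there. So a non-zero section over $C$ of a tensor bundle of $Y$ has no zeros. In particular, $b$ has constant rank along $C$. By Lemma \ref{ratio}, some tensor of $M$ has a zero on $\pi^{-1}(C)$ without vanishing identically there.

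If $b$ has rank zero, the filtration $V\subset TM$ has quotients $\pi^*\Omega^1_Y$ and $\pi^*TY$, and a leading component gives a contradiction. If $b$ has rank one, put $D=V\cap V^\perp$ and use the filtration $D\subset V^\perp\subset D^\perp\subset TM$ over $\pi^{-1}(C)$. The squares of its quotients are $\pi^*K_Y^2$, $\cO$, $\cO$ and $\pi^*K_Y^{-2}$. The square of a leading component gives the same contradiction.

\subsection{The cases $d=3$ and $d=4$}
A Moishezon manifold with a holomorphic affine connection is finitely covered by a torus \cite[Proposition 3.3]{BD1}. With Lemma \ref{ratio}, this excludes $d=4$.

Let $d=3$. The holonomy covers of the leaves are elliptic curves, and their discriminant trivializes $V^{-12}$. On a finite cover, $V$ is thus spanned by a nowhere vanishing field $X$. The invariants $g_2,g_3$ of its period lattice $\Lambda$ are holomorphic on $M$, hence constant. So $X$ generates an action of $\CC/\Lambda$. This compact complex group acts trivially on tensors, so $X$ is Killing.

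If $X$ is null, $X^\flat$ descends to the Moishezon orbifold $Y$, so it is closed and $X$ is parallel. The null lines of $X^\perp/\CC X$ then descend to $Y$ with their connections. A leading component contradicts Lemma \ref{residue}.

Otherwise we may assume $g(X,X)=1$. Then $\nabla X$ is a skew endomorphism of the oriented rank three bundle $X^\perp$, that is, a vector field in $X^\perp$. It vanishes by Lemma \ref{ratio}, so $X^\flat$ is closed.

Its period group contains $\Lambda$. Choose a subgroup $\Pi\supset\Lambda$ of finite index in it, with $\Pi/\Lambda$ torsion free. On the corresponding cover, $\CC/\Lambda$ acts freely. Now $Y$ is a Moishezon manifold with a holomorphic metric, so we may assume that it is a torus. The horizontal lifts of its vector fields contradict Lemma \ref{ratio}.

This proves Theorem \ref{precise}(i).

\section{Reductive isotropy}\label{reductive}

From now on $\fg$ is transitive. An orbit of $\fg$ in $P$ is a principal bundle over $M$. After a finite cover, its group $H$ is the identity component of the stabilizer of a point of $\cZ$. So every $\fh$-invariant tensor on $T=\fg/\fh$ defines a global tensor on $M$.

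A vector fixed by a Borel subalgebra of $\sltwo$ is fixed by $\sltwo$. Hence:

\smallskip
$(*)$ \emph{If $\fh$ contains a Borel subalgebra of some copy of $\sltwo$ in $\so(4)$, it contains that copy.}
\smallskip

Write $\so(4)=\sltwo^+\oplus\sltwo^-=\Lambda^+\oplus\Lambda^-$. Let $\fu$ be the unipotent radical of $\fh$, and let $\CC_\chi$ be the $\fg$-module $\det\fg$.

\begin{lemma}\label{obstructions}
(i) Some cocycle of $\fg$ with values in $\CC_\chi$, of degree $\dim\fu$, is non-zero on $\det\fu$. In particular, $\chi=0$ if $\fu=0$.

(ii) Let $\omega$ and $\eta$ be closed holomorphic forms on $M$ whose degrees add up to $4$. If $\omega$ has positive degree and its class is a multiple of a real class, then $\omega\wedge\eta=0$.
\end{lemma}

\begin{proof}
(i) This is Proposition \ref{orbits}(i), combined with Poincar\'e duality for $\fg$.

(ii) The class of $\bar\omega$ is a multiple of that of $\omega$. So $\int\omega\wedge\eta\wedge\bar\omega\wedge\bar\eta$ is a multiple of $\int\omega\wedge\eta\wedge\omega\wedge\bar\eta$, which vanishes by type.
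\end{proof}

Part (ii) applies to the characteristic forms of holomorphic connections.

\begin{proposition}
Theorem \ref{precise}(ii) holds if $\fh$ is reductive.
\end{proposition}

\begin{proof}
The algebra $\fg$ is unimodular. The case $\fh=0$ is Proposition \ref{groups}. Four cases remain.

\emph{The isotropy is $\so(3)$.} There is an invariant unit field $X$, and $\nabla X$ is a scalar on $X^\perp$. Its divergence is zero, so $X$ is parallel. The factor $X^\perp$ has isotropy $\so(3)$, hence constant curvature.

\emph{The isotropy contains a simple ideal of $\so(4)$, say $\sltwo^-$.} Then $R$ preserves $\Lambda^\pm$ and is a scalar $\lambda$ on $\Lambda^-$. The Pontryagin form of $\Lambda^-$ is a non-zero multiple of $\lambda^2\vol$, so $\lambda=0$. Since $-1\in H$, the metric is locally symmetric and $R$ takes values in $\fh$.

So $R$ is an invariant element of $S^2(\fh\cap\sltwo^+)$, and it is traceless by the Bianchi identity. As $\fh\cap\sltwo^+$ is zero, a Cartan subalgebra or $\sltwo^+$, we get $R=0$.

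\emph{The group $H$ is a torus with no zero weight on $T$.} There is no invariant $3$-form, so all invariant $2$-forms are closed. The wedge product is non-degenerate on them. By Lemma \ref{obstructions}(ii), the invariant $H$-connection is flat. This means that the sum $\fm$ of the non-zero weight spaces of $\fg$ is an ideal.

If $\fm$ is abelian, $g$ is flat. Otherwise $H$ has dimension one and the weights are proportional to $\pm1,\pm2$. The only brackets in $\fm$ are $[x_2,x_{-1}]=ax_1$ and $[x_{-2},x_1]=bx_{-1}$, and the Jacobi identity gives $ab=0$. If, say, $b=0$, Lemma \ref{wave} applies with $\fz=\CC x_1$ and $\fn=\langle x_1,x_2,x_{-2}\rangle$.

\emph{The isotropy is $\CC t$, with weights $0,0,1,-1$ on $T$.} Write $\fg=\fg_0\oplus\CC x_+\oplus\CC x_-$. Let $\alpha_\pm$ be the characters of $\fg_0$ on $x_\pm$, and put $z=[x_+,x_-]$. Then $[X,z]=(\alpha_++\alpha_-)(X)z$ for $X\in\fg_0$. In particular, $\alpha_-(z)=-\alpha_+(z)$.

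Suppose $\alpha_+(z)\ne0$. Then $\langle x_+,x_-,z\rangle$ is an ideal isomorphic to $\sltwo$, and $\fg=\sltwo\oplus\CC^2$ by unimodularity. If $t\in\sltwo$, the curvature of the invariant $H$-connection, multiplied by the area form of $\CC^2$, is a volume form. This contradicts Lemma \ref{obstructions}(ii). So $t\notin\sltwo$, and Lemma \ref{product} applies.

Suppose $\alpha_+(z)=0$. The plane $\fk_0=\ker(\alpha_+-\alpha_-)$ is an ideal of $\fg_0$, complementary to $t$ and containing $z$. Choose a line $\fz\subset\fk_0\cap\ker\alpha_+$ containing $z$. If $\alpha_+$ is non-zero on $\fk_0$, then $\fz\supset[\fk_0,\fk_0]$. Otherwise $\fk_0$ is unimodular, hence abelian. In both cases $\fz$ and $\fn=\fz\oplus\CC x_+\oplus\CC x_-$ are ideals of $\fg$. Replace the metric on $\fk_0$ by one for which $\fz$ is null. The new metric is invariant, and Lemma \ref{wave} applies.
\end{proof}

\section{Non-reductive isotropy}\label{unipotent}

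Write $\fh=\fl\ltimes\fu$, with $\fl$ reductive and $\dim\fu\in\{1,2\}$. A nilpotent element $y\neq0$ of $\so(4)$ has rank two and Jordan type $(3,1)$ or $(2,2)$. In particular, $y^3=0$. A $y$-stable hyperplane is of the form $v^\perp$, with $yv=0$. If $v$ is null, then $y(v^\perp)=\CC v$. Otherwise $y$ is a single Jordan block on $v^\perp$.

\subsection{The case $\dim\fu=2$}

\begin{proposition}
If $\dim\fu=2$, then $g$ is a plane wave.
\end{proposition}

\begin{proof}
We have $\fu=\xi\wedge\xi^\perp$ for an invariant null line $\CC\xi$. The covectors fixed by $\fu$ are the multiples of $\xi^\flat$. So $\nabla_v\xi\equiv g(\xi,v)w$ modulo $\xi$, where $w\in\xi^\perp/\CC\xi$ is fixed by $\fh$.

Suppose $w=0$, so that the line is parallel. A curvature tensor fixed by $\fu$ is a sum of highest weight vectors, that is, an element of $S^2\fu$ plus a tensor of constant curvature. The latter vanishes, as $R$ preserves the line. So $R\xi=0$, and $\xi$ can be chosen locally parallel. The tensor $\nabla R\in T^*\otimes S^2\fu$ is fixed by $\fu$, so it lies in $\xi^\flat\otimes S^2\fu$. Hence $g$ is a plane wave.

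Suppose now $w\neq0$. Then $\fl$ acts trivially on $\xi^\perp/\CC\xi$. If $\fl\ne0$, then $\fh$ contains a Borel subalgebra of some $\so(3)$, against $(*)$. So $\fh=\fu$ and $\xi$ is an invariant field. Invariance of $\nabla\xi$ gives $d\xi^\flat=2\,\xi^\flat\wedge w^\flat$.

Thus $\fp=\ker\xi^\flat$ is a subalgebra of codimension one in $\fg$, acting on $\fg/\fp$ by a non-zero multiple of $w^\flat$. This character vanishes on $\fu$ but not on $[\fu,\fg]$, so it does not extend to $\fg$. By Lie's classification of actions on a line, $\fg$ acts on the local leaf space of $\xi^\perp$ through $\sltwo$, and $\fu$ maps onto a nilpotent line.

So $\fg=\fs\ltimes\fk$, where $\fs=\langle e,h,f\rangle\simeq\sltwo$ and $\dim\fk=3$. The algebra $\fu$ has a basis $y_1=e+k$, $y_2$, with $k,y_2\in\fk$. By Lemma \ref{obstructions}(i), some $2$-cocycle $c$ has $c(y_1,y_2)\neq0$. By the Hochschild--Serre theorem \cite{HS}, we may take it $\fs$-invariant and basic. It is then an invariant $2$-form on $\fk$ with $c(k,y_2)\neq0$. In particular, $\fk$ is not the adjoint module. Nor is it the trivial module, for then $y_2$ would have rank at most one on $T$.

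Therefore $\fk=\CC^2\oplus\CC z$, and $k,y_2$ project to a basis of $\CC^2$. The brackets of $\fk$ are $[z,q]=\mu q$ and $[q,q']=\mu'\det(q,q')z$, with $\mu\mu'=0$. If $\mu\ne0$, then $k,y_2\in\CC^2$, because $\chi$ vanishes on $\fu$. In all cases $[y_1,y_2]=0$ gives $\mu'=0$ and $[e,y_2]=0$.

We can thus write $y_2=q_1+\gamma z$ and $k\equiv q_2$ modulo $\langle q_1,z\rangle$, where $[e,q_2]=q_1$. If $\gamma=0$, then $y_2$ has rank one on $T$. If $\gamma\ne0$, then $\fk$ is abelian and $(\ad y_1)^3f\equiv3q_1\not\equiv0$ modulo $\fu$. Both are impossible.
\end{proof}

\subsection{The case $\dim\fu=1$: algebraic models}
Let $\fu=\CC y$. Lemma \ref{obstructions}(i) provides $\phi\in\fg^*$ with $\phi(y)=1$ and
$$\phi([X,X'])=\chi(X)\phi(X')-\chi(X')\phi(X).$$
In other words, $(\chi,\phi)$ is a homomorphism from $\fg$ to $\aff$.

In the next two lemmas, $\fg'$ is any transitive algebra of local isometric vector fields whose isotropy is $\CC y$.

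\begin{lemma}\label{nilpotent}
If $\fg'=\CC y\ltimes\fg_1$ with $\fg_1$ nilpotent, then $g$ is a plane wave.
\end{lemma}

\begin{proof}
The algebra $\fg'$ is nilpotent, and $y$ is a derivation of $\fg_1\simeq T$. We check the hypotheses of Lemma \ref{wave}, recalling that a subalgebra of codimension one in $\fg_1$ is an ideal.

In type $(2,2)$, the plane $B=\ker y=\operatorname{im}y$ is abelian, since $2[ya,ya']=y^2[a,a']=0$. Choose a basis $b_1=ya_1$, $b_2=ya_2$ of $B$ with $b_2$ central. Then $b_2^\perp=B\oplus\CC a_2$. The bracket $[b_1,a_2]=y[a_1,a_2]$ lies in $B$, hence in $\CC b_2$ by nilpotency. Take $\fz=\CC b_2$ and $\fn=b_2^\perp$.

In type $(3,1)$, let $b=ya$ and $c=yb\neq0$, and put $\fn=\ker y^2=c^\perp$. The same identity shows that $\fn$ is a subalgebra, hence an ideal. Then $[a,c]=y[a,b]\in\CC c$ and $[b,c]=y[a,c]=0$. For $v\in\ker y$ we have $[v,c]=y[v,b]\in\CC c$. So $\fz=\CC c$ is an ideal. By nilpotency it is central and $\fn/\fz$ is abelian.
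\end{proof}

\begin{lemma}\label{models}
Let $\fg'=\CC t\oplus\CC y\oplus\fk$, where $\fk$ is a unimodular ideal on which $\ad t$ has trace zero. Assume $[t,y]\equiv\epsilon y$ modulo $\fk$, with $\epsilon\in\{0,1\}$. If $\epsilon=0$, assume either that $\fk=\sltwo$, or that $\fk$ is nilpotent and $\ad t|_\fk$ is not. Then one of the following holds.

(a) The metric $g$ is a plane wave.

(b) $\fk=\sltwo$, and $\fg'$ preserves a metric locally isometric to $\CC\times S_3$.

(c) $\epsilon=1$, and $\fg'$ preserves a flat metric.

(d) $\epsilon=1$, and up to conjugation $(\fg',y)$ is one of two exceptional pairs:

\begin{enumerate}
\item[(E1)] $\fg'=\langle t,y_0,p,q,z\rangle$, where $\ad t$ has eigenvalues $1,-\frac12,\frac12,0$ on $y_0,p,q,z$, the other brackets are $[p,y_0]=q$ and $[p,q]=z$, and $y=y_0+\gamma z$ with $\gamma\neq0$;
\item[(E2)] $\fg'=\langle s,x_+,x_-\rangle\oplus\langle t,y_0\rangle$, where $[s,x_\pm]=\pm x_\pm$ and $[t,y_0]=y_0$, and $y=y_0+x_++x_-$.
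\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $\fk$ is a $y$-stable hyperplane of $T$. Let $D_t$ and $D_y$ be the derivations of $\fk$ induced by $t$ and $y$. Then $[D_t,D_y]=\epsilon D_y$ modulo inner derivations.

\emph{Case $\fk=\sltwo$.} We have $\fg'=\sltwo\oplus\fr$ and $y=(e,y_0)$, with $e$ nilpotent. The algebra $\fr$ is abelian, or it is $\aff$ with derived algebra $\CC y_0$. In both cases $y_0\mapsto e$ extends to a homomorphism, and Lemma \ref{product} gives (b).

\emph{Case $\fk=\CC^3$.} If $\fk$ is degenerate, its null line $D_y\fk$ is an ideal, and Lemma \ref{wave} gives (a).

Otherwise $D_y$ is a single Jordan block, so $D_t$ has eigenvalues $-\epsilon,0,\epsilon$, and $\epsilon=1$. Choosing $t$ orthogonal to $\fk$, we get $[t,y]=y$. Let $a$ be an eigenvector of $D_t$ for $-1$. In the basis $a,D_ya,D_y^2a$, both derivations preserve the form $2x_1x_3-x_2^2$. Letting $t$ also translate a second factor $\CC$, we obtain an isometric action on flat $\CC^3\times\CC$ with isotropy $\CC y$. This is (c).

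\emph{Case $\fk=\mathfrak{heis}$, with center $\fz$.} The derivation $D_t$ kills $\fz$ and has trace zero on $\fk/\fz$. If $D_y\fk\subset\fz$, then $\fk$ is degenerate with null line $\fz$, and we get (a).

Otherwise $D_t$ has eigenvalues $\pm\epsilon/2$ on $\fk/\fz$, so $\epsilon=1$. The eigenvectors of $\ad t$ give the brackets of (E1), with $y=y_0+\alpha p+\beta q+\gamma z$. On $T$ we compute $y^3t=-\frac32\alpha^2z$, so $\alpha=0$. Conjugating by $\exp(\CC p)$, we may assume $\beta=0$. Then $\gamma\neq0$, since $y$ has rank two.

\emph{Case $\fk=\mathfrak{sol}$.} Here $\epsilon=1$. Traceless derivations of $\mathfrak{sol}$ are inner, so $\fg'=\mathfrak{sol}\oplus\aff$ and $y=y_0+\alpha x_++\beta x_-$. The rank of $y$ is two only if $\alpha\beta\ne0$. This is (E2).
\end{proof}

\subsection{Completeness and holonomy}

\begin{proposition}\label{exceptions}
The pair $(\fg,\fh)$ is neither (E1) nor (E2).
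\end{proposition}

\begin{proof}
Assume that it is. Then $M$ has a $(G,G/H)$-structure, with $G$ simply connected. Let $\Gamma\subset G$ be its holonomy and $N=[G,G]$. Let $A\supset H$ be the abelian normal subgroup with Lie algebra $\langle y_0,q,z\rangle$ in (E1), and $\langle y_0,x_+,x_-\rangle$ in (E2).

The projection $G/H\to G/A$ defines a Lie foliation on $M$. As $M$ is compact, the induced map $\widetilde M\to G/A$ is a fibration \cite{Mol}, with connected fibers. The group $A/H\simeq\CC^2$ acts on $G/H$ on the right, simply transitively on the fibers over $G/A$. Its generators are invariant fields, so they define complete fields on $M$. Hence the developing map is bijective on each fiber. So $M=\Gamma\backslash G/H$, with $\Gamma$ acting properly.

By Malcev's theorem \cite{Ra}, $\Gamma\cap N$ is a cocompact lattice in a connected real subgroup $L\subset N$, normalized by $\Gamma$. The group $L$ also acts properly, hence freely. So its Lie algebra contains no non-zero multiple of a conjugate of $y$.

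The image of $\Gamma$ spans $G/N$ over the reals, by compactness. So some $\gamma_0\in\Gamma$ acts on the Lie algebra of $N$ with eigenvalues of distinct moduli, all different from $1$ except the eigenvalue of $z$. After a conjugation, its eigenlines are spanned by the basis vectors above. The Lie algebra of $L$ is then the sum of its intersections with these lines.

Let $v$ be one of $y_0,p$ in (E1), or one of $y_0,x_+,x_-$ in (E2). The other four basis vectors span the Lie algebra of a subgroup $G_v$. It is the stabilizer of the origin for an affine action of $G$ on $\CC v$, and the origin is the only fixed point of $\gamma_0$.

We claim that $\Gamma\not\subset G_v$. For $v=p$, an inclusion would give a non-constant holomorphic map $M\to G_p\backslash G/H\simeq\CC$. For the other $v$, the group $G_v$ is simply transitive on $G/H$, and an inclusion would make $M$ parallelizable. As all tensors are invariant, this would force $\fh=0$.

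So some commutator with $\gamma_0$ has a non-zero component along $v$, and the Lie algebra of $L$ contains a non-zero multiple of each $v$. In (E2) it therefore contains a vector with three non-zero coordinates. In (E1) it contains non-zero multiples of $y_0$ and of $[p,[p,y_0]]=z$, hence their sum. In both cases this vector is a multiple of a conjugate of $y$, a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{precise}}
It remains to go through the possible $\fl$ when $\fu=\CC y$.

\emph{Suppose $\fl=0$ and $\chi=0$.} Then $\fg_1=\ker\phi$ is a unimodular ideal complementary to $y$. If it is nilpotent, apply Lemma \ref{nilpotent}. Otherwise apply Lemma \ref{models} with $\epsilon=0$, taking for $\fk$ the Levi factor of $\fg_1$ or, if $\fg_1$ is solvable, its nilradical. Note that $g$ itself is a plane wave whenever $\fg_1$ is solvable.

\emph{Suppose $\fl=0$ and $\chi\ne0$.} Take $\fk=\ker\chi\cap\ker\phi$, and choose $t$ with $\chi(t)=1$ and $\phi(t)=0$. Then $[t,y]\equiv y$ modulo $\fk$, and $\ad t$ has trace $\chi(t)-1=0$ on $\fk$. Lemma \ref{models} and Proposition \ref{exceptions} conclude.

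\emph{Suppose $\fl\ne0$.} By $(*)$, $y$ has type $(2,2)$, say $y\in\sltwo^+$. Again by $(*)$, either $\fl\subset\sltwo^-$, or $\fl$ is a line acting non-trivially on $y$.

In the second case $(\chi,\phi)$ maps $\fh$ isomorphically onto $\aff$. Its kernel $\fg_1$ is a unimodular ideal complementary to $\fh$. It is solvable, because $\sltwo\oplus\CC$ has no nilpotent derivation of type $(2,2)$. The argument of the first paragraph, applied to $\CC y\ltimes\fg_1$, shows that $g$ is a plane wave.

In the first case $-1\in H$, so $g$ is locally symmetric and $\chi=0$. The curvature takes values in $\fh\cap[\fg,\fg]$, hence in $\fh\cap\ker\phi$. This last algebra is $\sltwo^-$, or a line $\CC(h+cy)$ with $h\in\sltwo^-$ semisimple. In neither case does its symmetric square contain a non-zero invariant tensor satisfying the Bianchi identity. So $g$ is flat.

This completes the proof of Theorem \ref{precise}, and with it that of Theorem \ref{main}. \qed

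\end{document}
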